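\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem*{de}{Definition}
\newtheorem*{nthm}{Theorem}
\newtheorem*{nlem}{Lemma}
\newtheorem*{nprop}{Proposition}
\newtheorem*{ncor}{Corollary}
\numberwithin{equation}{section}

\newcommand{\K}{\mathcal{K}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Sph}{\mathcal{S}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ab}{|\cdot|}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sm}{Sm}
\DeclareMathOperator{\Pro}{Pro}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Local Langlands for $p$-adic Kac-Moody groups]{Smooth Representations and the Local Langlands Correspondence for $p$-adic Kac-Moody Groups}
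\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Braverman, Kazhdan and Patnaik attached an Iwahori-Hecke algebra to a $p$-adic loop group. We study the representations of the group itself, for any Kac-Moody group and with no restriction on $p$-adic ramification. We prove that a subquotient of a parabolically induced representation is the same thing as a compatible system of representations of the Levi subgroups of finite type. This gives a Bernstein decomposition, in which the Iwahori block is described by the Hecke algebra. We then classify the irreducible objects whose exponents are bounded by the Tits cone; for loop groups these are all those of non-critical level. Their parametrization by Langlands parameters in the dual Kac-Moody group follows from the tempered correspondence for the Levi subgroups. It is unconditional for the loop group of $GL_n$, and for the Iwahori block of every Kac-Moody group.
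\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $\K$ is a finite extension of $\mathbb{Q}_p$, with ring of integers $\mathcal{O}$, uniformizer $\varpi$, residue field of order $q$ and Weil group $W_\K$. One letter stands both for an algebraic group over $\K$ and for its group of points. All representations are complex.

\subsection{Finite Dimensional Case}
We start from the facts about reductive groups whose Kac-Moody counterparts are the subject of this paper. Let $L$ be a split reductive group over $\K$.

\subsubsection{Blocks and Hecke algebras}\label{fin-blocks}
The category of smooth representations of $L$ is a product of blocks, indexed by inertial classes of cuspidal representations of Levi subgroups \cite{Be}. The \emph{Iwahori block} is the one containing the unramified principal series. Taking Iwahori-fixed vectors identifies it with the category of modules over the affine Hecke algebra \cite{Bo}. Under this identification the normalized Jacquet functors become restriction to the parabolic subalgebras of the Bernstein presentation \cite[\S7]{BuK}.

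\subsubsection{Langlands parameters}\label{fin-llc}
A \emph{parameter} for $L$ is a continuous homomorphism $\phi:W_\K\times SL_2(\C)\to L^\vee$ which is algebraic on $SL_2(\C)$ and sends $W_\K$ to semisimple elements. It is \emph{tempered} if $\phi(W_\K)$ is bounded. Put $S_\phi=\pi_0(Z_{L^\vee}(\phi)/Z(L^\vee))$. The Langlands classification (see \cite{Ko}) reduces the local Langlands correspondence to its tempered case:
\begin{enumerate}
\item[\textbf{LLC}] The irreducible tempered representations of $L$ are in bijection with the conjugacy classes of pairs $(\phi,\eta)$, where $\phi$ is a tempered parameter and $\eta$ is an irreducible representation of $S_\phi$.
\end{enumerate}
This is known for products of general linear groups, where $S_\phi=1$ \cite{HT,He}. Its restriction to the Iwahori block is known for every $L$ \cite{KL,Re,ABPS}. The pairs which occur there are those for which $\phi$ is trivial on inertia and $\eta$ is \emph{of Springer type}. This means that $\eta$ occurs in the homology of the variety of Borel subgroups of $L^\vee$ containing $\phi(W_\K\times B_2)$, where $B_2\subset SL_2(\C)$ is the upper triangular subgroup.

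\subsection{The Kac-Moody Case}

\subsubsection{Earlier work}
Braverman and Kazhdan proposed in \cite[\S1.3]{BK2} to extend the theory of smooth representations, and the Langlands correspondence, to Kac-Moody groups. The spherical and Iwahori-Hecke algebras of a $p$-adic loop group were constructed in \cite{BK1} and \cite{BKP}, and the Iwahori-Hecke algebra of a general Kac-Moody group in \cite{BGR}. Modules over these algebras have been studied by Vasserot \cite{Va}, who classified the simple weight modules of the double affine Hecke algebra, and by H\'ebert \cite{Heb}, who treats principal series in general.

Less is known about representations of the groups. Kapranov \cite{Kap} and Gaitsgory and Kazhdan \cite{GK1} showed that a loop group should be made to act on pro-vector spaces, and found the double affine Hecke algebra among the intertwining operators of the principal series. In \cite{GK2} it is proved that a cuspidal irreducible representation of the underlying reductive group induces an irreducible representation of the loop group. We know of no earlier classification of irreducible representations in this setting, and of no equivalence with modules over the Hecke algebra.

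\subsubsection{Notations on groups and representations}\label{intro-not}
Let $G$ be the maximal Kac-Moody group over $\K$ attached to a root datum with simple roots $\alpha_i$, $i\in I$, and infinite Weyl group $W$. The Cartan matrix need not be symmetrizable. In the untwisted affine case, $G$ is the formal loop group with its central extension and loop rotation. A subset $J\subset I$ is \emph{spherical} if $W_J$ is finite. It then defines a parabolic subgroup $P_J=L_J\ltimes U_J$ with $L_J$ split reductive.

A smooth representation $V$ of $G$ is a complete topological vector space on which each $P_J$ acts as an inverse limit of smooth representations (Definition \ref{def-smooth}). Let $\M(L_J)$ be the category of inverse limits of sequences of smooth representations of $L_J$ of finite length. We call $V$ \emph{admissible} if each Jacquet module $V_{U_J}$ lies in $\M(L_J)$. We call it \emph{tame} if it contains no nondegenerate character of a Moy-Prasad subgroup (Definition \ref{def-tame}). For a loop group, tameness refers to the loop variable and places no bound on the $p$-adic depth. Let $\M(G)$ be the category of tame admissible representations.

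A \emph{system} is a family $M=(M_J)$ with $M_J\in\M(L_J)$ for each spherical $J$, together with transitive $P_{J'}$-equivariant maps $M_J\to M_{J'}$ for $J'\subset J$ which identify $M_{J'}$ with $(M_J)_{U_{J'}}$. Systems form an abelian category which is defined by reductive groups alone.

\subsubsection{The gluing theorem}\label{thm-glue}
Our first main result describes $\M(G)$ completely.

\begin{nthm}
\begin{enumerate}
\item For an admissible representation $V$ the following are equivalent:
\begin{enumerate}
\item $V$ is tame;
\item $V$ is a subquotient of some $\bigoplus_J\Ind_J N_J$ with $N_J\in\M(L_J)$;
\item $V$ is a closed subrepresentation of such a sum.
\end{enumerate}
\item The functor $V\mapsto(V_{U_J})_J$ is an equivalence from $\M(G)$ to the category of systems. In particular $\M(G)$ is abelian. Closed subrepresentations correspond to subsystems.
\end{enumerate}
\end{nthm}

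\subsubsection{Blocks and the Iwahori-Hecke algebra}\label{cor-blocks}
Let $\HH$ be the algebra generated by the Hecke algebra of $W$ and by the group algebra $\C[\Lambda^\vee]$ of the cocharacter lattice, subject to the Bernstein relations. By \cite{BKP,BGR}, the Iwahori-Hecke algebra is the subalgebra $\HH_+\subset\HH$ in which $\Lambda^\vee$ is replaced by its intersection with the Tits cone.

\begin{ncor}
\begin{enumerate}
\item Every object of $\M(G)$ is canonically a product of components, indexed by the pairs $(L_J,\sigma)$ with $\sigma$ cuspidal irreducible, taken up to $W$-conjugacy and unramified twist.
\item The Iwahori block of $\M(G)$ is anti-equivalent to the category of right $\HH$-modules of at most countable dimension on which $\C[\Lambda^\vee]$ acts locally finitely.
\item If $J$ is a maximal spherical subset and $\sigma$ is cuspidal and irreducible, then $\Ind_J\sigma$ is irreducible.
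\end{enumerate}
\end{ncor}

Part (2) is the analogue of Borel's theorem. It turns the results of \cite{Va,Heb} into statements about $G$. Part (3) is the counterpart for all Kac-Moody groups of the theorem of \cite{GK2}.

\subsubsection{Irreducible representations}\label{thm-class}
Let $\Ch^*$ be the set of dominant real weights $\nu$ for which $J(\nu)=\{i:\nu(\alpha_i^\vee)=0\}$ is spherical. Let $\eps=\pm$. We say that $V\in\M(G)$ has \emph{sign $\eps$} if $\eps$ times its exponents lie below an element of $\Ch^*$, with finite multiplicities (Definition \ref{def-sign}). This is the same kind of support condition as in the completions used in \cite{BK1,BKP}.

Call a representation of $L_J$ \emph{$(-)$-tempered} if it is tempered, and \emph{$(+)$-tempered} if it is the Aubert dual of a tempered one. A \emph{Langlands triple} of sign $\eps$ is a triple $(J,\tau,\nu)$ with $\nu\in\Ch^*$, $J=J(\nu)$, and $\tau$ an irreducible $\eps$-tempered representation of $L_J$. Write $i_J$ for normalized induction.

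\begin{nthm}
For each Langlands triple, $i_J(\tau\otimes\ab^{\eps\nu})$ has a unique irreducible subrepresentation $V(J,\tau,\nu)$. The map $(J,\tau,\nu)\mapsto V(J,\tau,\nu)$ is a bijection from the Langlands triples of sign $\eps$ to the isomorphism classes of irreducible objects of $\M(G)$ of sign $\eps$.

If $G$ is of affine type, the central $\K^*$ acts on each irreducible object of $\M(G)$ by a character $\omega$. The object has a sign if and only if it is of \emph{non-critical level}, that is, $|\omega|\neq\ab^{h^\vee}$, where $h^\vee$ is the dual Coxeter number.
\end{nthm}

\subsubsection{The Langlands correspondence}\label{thm-llc}
Let $G^\vee$ be the minimal complex Kac-Moody group of the dual root datum. A \emph{parameter} for $G$ is a homomorphism $\phi:W_\K\times SL_2(\C)\to G^\vee$ which is conjugate to a parameter for some $L_J$. It has \emph{sign $\eps$} if its hyperbolic part lies in $\eps$ times the interior of the Tits cone (\S\ref{param-def}). The centralizer of such a parameter is an algebraic group, and we put $S_\phi=\pi_0(Z_{G^\vee}(\phi)/Z(G^\vee))$.

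\begin{nthm}
\begin{enumerate}
\item Suppose that \textup{\textbf{LLC}} holds for the groups $L_J$. Then the irreducible objects of $\M(G)$ of sign $\eps$ are in bijection with the $G^\vee$-conjugacy classes of pairs $(\phi,\eta)$, where $\phi$ is a parameter of sign $\eps$ and $\eta$ is an irreducible representation of $S_\phi$.
\item Let $G$ be the affine group of $GL_n$ defined in \S\ref{gln}. Then, unconditionally, the irreducible objects of $\M(G)$ of non-critical level are in bijection with the conjugacy classes of parameters of non-critical level.
\item For every $G$, unconditionally, the irreducible objects of sign $\eps$ in the Iwahori block are in bijection with the classes of those pairs $(\phi,\eta)$ of sign $\eps$ for which $\phi$ is trivial on inertia and $\eta$ is of Springer type for the Levi subgroup centralizing the hyperbolic part of $\phi$.
\end{enumerate}
\end{nthm}

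For loop groups, the classification of $\HH$-modules underlying (3) is a form of Vasserot's.

\subsubsection{Scope and methods}
We do not classify the representations which are not tame. Theorem \ref{thm-glue} and its corollary hold for all exponents, and in particular at the critical level, but we parametrize only the irreducible objects which have a sign.

There are two obstacles to Theorem \ref{thm-glue}. The first is that an induced representation might have a subquotient all of whose Jacquet modules vanish. For a reductive group one excludes this using the projectivity of cuspidal representations, which is not available here. In \S\ref{sec-tame} we use instead a descent inside the Tits cone, modelled on the argument of Moy and Prasad for minimal $K$-types \cite{MP}, with $\K$ in the role of the residue field.

The second obstacle is to construct a representation with prescribed Jacquet modules. In \S\ref{sec-glue} we regard a system as a coefficient system on the Davis realization \cite{Da} of the building of $G$. The cancellation we use is that of Aubert \cite{Au}, and the lifting of vectors is Casselman's \cite{Ca}. The statement itself is in the spirit of the resolutions of Schneider and Stuhler \cite{SS} and of the colimit theorem of Tao and Travkin \cite{TT}. The argument of \S\ref{sec-class} follows Langlands, with orthogonal projection replaced by an order-theoretic construction.

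\section{Basic Notations on Roots and Groups}

\subsection{Root Data}

\subsubsection{Notations}\label{roots}
Let $\Lambda$ and $\Lambda^\vee$ be the character and cocharacter lattices. We assume that the $\alpha_i\in\Lambda$ are linearly independent, and likewise the $\alpha_i^\vee\in\Lambda^\vee$. Put $\fa=\Lambda^\vee\otimes\R$. Let $R_+$ be the set of positive roots, real and imaginary. Let $R_J$ be the set of roots in the span of the $\alpha_j$ with $j\in J$, and let $\Sph$ be the poset of spherical subsets of $I$.

For $\lambda,\mu\in\fa^*$ we write $\lambda\le\mu$ if $\mu-\lambda$ is a non-negative real combination of simple roots. The sum of its coefficients is then $\hgt(\mu-\lambda)$. For $J\in\Sph$ let
\[
\fa_J^*=\{\lambda\in\fa^*:\lambda(\alpha_j^\vee)=0\text{ for } j\in J\},
\]
and let $p_J:\fa^*\to\fa_J^*$ be the projection along the span of $R_J$. It is the average over $W_J$. It preserves $\le$, because the inverse of a Cartan matrix of finite type has non-negative entries.

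\subsubsection{The Tits cone}\label{tits}
Let $\Ch$ be the set of dominant $x\in\fa$ for which $J(x)=\{i:\alpha_i(x)=0\}$ is spherical. Then $X=W\Ch$ and $X^*=W\Ch^*$ are the interiors of the Tits cones in $\fa$ and $\fa^*$. We need two standard facts \cite[Ch.~3--5]{Kac}.
\begin{enumerate}
\item[\textbf{R1}] For $J\in\Sph$ and any $n$, only finitely many positive roots have total coefficient at most $n$ on the simple roots outside $J$. In particular, for $x\in\Ch$ only finitely many $\alpha\in R_+$ have $\alpha(x)\le1$.
\item[\textbf{R2}] For $J\notin\Sph$ there is $\kappa_J\ge0$ of height $1$, supported on $J$, with $\kappa_J(\alpha_i^\vee)\le0$ for all $i\in I$.
\end{enumerate}
The support of $\kappa_J$ is not spherical, and $w\kappa_J\ge\kappa_J$ for all $w\in W$. Hence
\begin{equation}\label{kappa-pos}
\kappa_J(y)>0\qquad\text{for all } y\in X.
\end{equation}
Exchanging roots and coroots gives elements $\kappa_J^\vee\in\fa$ with the same properties.

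\subsubsection{Double cosets}\label{descents}
Fix $J'\in\Sph$, and let $w$ be the shortest element of $wW_{J'}$. Put
\[
D(w)=\{i:w^{-1}\alpha_i<0\},\qquad S(w)=\{i:w^{-1}\alpha_i=\alpha_j\text{ for some } j\in J'\}.
\]
The element $w$ is shortest in $W_JwW_{J'}$ if and only if $J\cap D(w)=\emptyset$. In that case $R_J\cap wR_{J'}=R_{J\cap S(w)}$, by Kilmoyer's theorem.

\begin{nlem}
The sets $D(w)$ and $S(w)$ are disjoint, and their union is spherical. The set $D(w)$ is empty only for $w=1$.
\end{nlem}
\begin{proof}
Only the sphericity needs an argument. Let $w_0$ be the longest element of $W_{J'}$. If $i\in S(w)$, then $w_0w^{-1}\alpha_i<0$. If $i\in D(w)$, the negative root $w^{-1}\alpha_i$ is not in $R_{J'}$, since $w$ preserves signs on $R_{J'}$. So again $w_0w^{-1}\alpha_i<0$. The union therefore lies in the left descent set of $ww_0$, and descent sets are spherical \cite[\S4.7]{Da}.
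\end{proof}

\subsection{Kac-Moody Groups}
We use the following facts about $G$, for which see \cite{Mat}, \cite[Ch.~VI--VIII]{Ku} and \cite[Ch.~8]{Mar}.

\subsubsection{Parabolic subgroups}
The group $G$ has a Tits system with Weyl group $W$ and Borel subgroup $B=P_\emptyset$. For $J\in\Sph$, the group $U_J$ is pro-unipotent with Lie algebra $\prod_{\alpha\in R_+\setminus R_J}\mathfrak{g}_\alpha$. The group $P_J$ is the inverse limit of its \emph{algebraic quotients}, obtained by discarding the roots of large total coefficient outside $J$. Every additively closed set of positive roots defines a closed subgroup of $U_\emptyset$ by exponentiation. Intersections such as $P_{J'}\cap w^{-1}P_Jw$ are described by their roots, as in the reductive case.

\subsubsection{Schubert varieties}
The set $P_J\backslash G$ is an increasing union of finite unions of Bruhat cells $Y$, each of which is the set of $\K$-points of a projective variety. Thus $Y$ is compact and totally disconnected. Closure relations are given by the Bruhat order, and each Schubert variety is the image of a Bott-Samelson variety. Over $Y$, the map $U_J\backslash G\to P_J\backslash G$ is a Zariski locally trivial $L_J$-torsor. If $Y$ is stable under $P_{J'}$, then $P_{J'}$ acts on $Y$ and on this torsor through an algebraic quotient.

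\section{Generalities on Smooth Representations}

\subsection{Categories}

\subsubsection{Smooth representations}\label{def-smooth}
Let $\Sm(P_J)$ be the category of representations of $P_J$ which factor through a smooth representation of an algebraic quotient.

\begin{de}
A \emph{smooth representation} of $G$ is a complete Hausdorff vector space $V$, with a countable basis of open subspaces and a linear action of $G$, which satisfies the following condition. For each $J\in\Sph$, the open $P_J$-stable subspaces $V'$ with $V/V'\in\Sm(P_J)$ form a basis of neighbourhoods of $0$.
\end{de}

Morphisms are continuous, and subrepresentations are closed.

\subsubsection{An abelian envelope}\label{envelope}
Let $\Pro(P_J)$ be the category of pro-objects of $\Sm(P_J)$ indexed by $\mathbb{N}$. It is abelian, and limits of towers in it are exact. After reindexing, a morphism is given level by level, and so are its kernel and cokernel. Exact functors on $\Sm(P_J)$ extend to exact functors on $\Pro(P_J)$. An object $(Z_n)$ is zero if and only if for every $n$ some transition map $Z_m\to Z_n$ vanishes.

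Let $\Pc$ be the category of families of objects of the $\Pro(P_J)$, $J\in\Sph$, equipped with transitive identifications of their restrictions to smaller parabolic subgroups. It is abelian. A smooth representation of $G$ defines an object of $\Pc$, and a subrepresentation defines a subobject. A morphism of smooth representations which is invertible in $\Pc$ is a topological isomorphism.

A unipotent group over $\K$ is an increasing union of compact open subgroups. So for an algebraic subgroup $H\subset U_\emptyset$ and a smooth character $\xi$ of $H$, the coinvariants $Z\mapsto Z_H$ and $Z\mapsto Z_{H,\xi}$ are exact functors on $\Pc$.

Towers of objects of finite length satisfy the Mittag-Leffler condition. Hence $\M(L_J)$ is the category of all such towers. It is closed under subquotients in $\Pro(P_J)$, and a morphism in it with dense image is an epimorphism. The Jacquet functors $\M(L_J)\to\M(L_{J'})$ commute with arbitrary intersections of subobjects, as one checks in each quotient of finite length.

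\subsection{Induction}

\subsubsection{Frobenius reciprocity}\label{frob}
A smooth representation $N$ of $L_J$ defines an equivariant sheaf on each $Y\subset P_J\backslash G$. Let $C^\infty(Y,N)$ be its space of sections, and put
\[
\Ind_JN=\varprojlim_Y C^\infty(Y,N).
\]
This is a space of functions $f:G\to N$ with $f(pg)=pf(g)$ for $p\in P_J$, and it is a smooth representation of $G$ under right translation. For $N\in\M(L_J)$ we pass to the inverse limit. For any smooth $V$,
\begin{equation}\label{frob-eq}
\Hom_G(V,\Ind_JN)=\Hom_{L_J}(V_{U_J},N).
\end{equation}
Indeed, a map $\psi:V\to N$ gives $v\mapsto(g\mapsto\psi(gv))$. To check this on a Schubert variety, we may suppose that $N$ is smooth. Let $(i_1,\dots,i_m)$ be a word for the variety, and choose open subspaces $\ker\psi\supset V_1\supset\dots\supset V_m$ with $V/V_k\in\Sm(P_{\{i_k\}})$. Then $\psi(g_1\cdots g_mv)$, for $g_k\in P_{\{i_k\}}$, depends only on $v$ modulo $V_m$ and is locally constant in $(g_1,\dots,g_m)$. This gives continuity in $v$ and local constancy on the Schubert variety.

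\subsubsection{The geometric lemma}\label{geom}
Let $J,J'\in\Sph$. As a representation of $P_{J'}$, the space $\Ind_JN$ is filtered by the orbits $P_J\backslash P_JwP_{J'}$, where $w$ is shortest in its double coset. Put $E=J\cap S(w)$. The piece attached to $w$ is compactly induced from the representation $N^w$ of $Q=P_{J'}\cap w^{-1}P_Jw$. From \S\ref{descents} we read off two facts:
\begin{enumerate}
\item[(i)] The roots of $Q$ are the roots $\alpha$ of $P_{J'}$ with $w\alpha>0$ or $w\alpha\in R_E$. So $Q$ depends on $J$ only through $E$.
\item[(ii)] The image of $w(Q\cap U_{J'})w^{-1}$ in $L_J$ is $L_J\cap U_E$.
\end{enumerate}
We may work in an algebraic quotient of $P_{J'}$. As in \cite[\S5]{BZ}, integration over $(Q\cap U_{J'})\backslash U_{J'}$ then identifies the $U_{J'}$-coinvariants of this piece, functorially in $N$, with
\begin{equation}\label{piece}
\Ind_{QU_{J'}}^{P_{J'}}\big((N_{U_E})^w\otimes\chi\big).
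\end{equation}
Here $\chi$ is the modulus character of this finite-dimensional quotient. In particular $\Ind_JN$ is admissible for $N\in\M(L_J)$.

\section{Tame Representations}\label{sec-tame}

\subsection{Nondegenerate Characters}

\subsubsection{Moy-Prasad subgroups}\label{def-tame}
For $x\in\Ch$, let $U_x^{>}\subset U_x^{\ge}$ be the subgroups defined by the roots with $\alpha(x)>1$ and with $\alpha(x)\ge1$ respectively. They are normal in $P_x:=P_{J(x)}$. By \textbf{R1}, their quotient is the finite-dimensional vector group $\bigoplus_{\alpha(x)=1}\mathfrak{g}_\alpha$.

For $y\in X$, let $H_{x,y}$ be the group between them which is obtained from $U_x^>$ by adding the roots with $\alpha(x)=1$ and $\alpha(y)>0$. For fixed $x$ there are only finitely many groups $H_{x,y}$.

\begin{de}
A smooth character $\xi$ of $U_x^\ge/U_x^>$ is \emph{degenerate} if it is trivial on a $P_x$-conjugate of some $H_{x,y}$. Put
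\[
\Phi_x(Z)=\bigoplus_{\xi\text{ nondegenerate}}Z_{U_x^\ge,\xi}\qquad(Z\in\Sm(P_x)).
\]
An object $Z\in\Pc$ is \emph{tame} if $\Phi_x(Z)=0$ for all $x\in\Ch$.
\end{de}

Since $\Phi_x$ is exact, subquotients of tame objects are tame. A smooth representation is tame if and only if no nonzero continuous functional on it transforms by a nondegenerate character.

\subsubsection{Induced representations}\label{ind-tame}

\begin{nprop}
For $N\in\M(L_J)$, the representation $\Ind_JN$ is tame.
\end{nprop}
\begin{proof}
Let $\xi$ be nondegenerate. By exactness we may suppose that $N$ is smooth, and consider only compactly supported sections $f$ on one orbit $P_J\backslash P_JwP_x$. We work in a sufficiently large algebraic quotient of $P_x$.

Put $H=U_x^\ge\cap w^{-1}U_Jw$. Then $HU_x^>=H_{x,y}$ with $y=w^{-1}y_0$, for any $y_0\in\Ch$ with $J(y_0)=J$. Hence $\xi$ is nontrivial on $p^{-1}Hp$ for every $p\in P_x$.

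Choose a compact set $\Omega\subset P_x$ such that $f$ is supported on $P_Jw\Omega$. By compactness there is a compact open subgroup $C\subset U_x^\ge$ such that $\xi$ is nontrivial on $C\cap p^{-1}Hp$ for every $p\in\Omega$. Put
\[
f'(g)=\int_Cf(gc)\,\xi(c)^{-1}\,dc.
\]
For $p\in\Omega$ and $u\in C\cap p^{-1}Hp$ we have $wpu\in U_Jwp$. Therefore $f'(wp)=f'(wpu)=\xi(u)f'(wp)$, which forces $f'(wp)=0$. As $f'$ is supported on $P_Jw\Omega C$, it vanishes. So $f$ has zero image in the $\xi$-coinvariants.
\end{proof}

\subsection{Descent in the Tits Cone}

\subsubsection{Nonvanishing of Jacquet modules}\label{descent}

\begin{nprop}
If $Z\in\Pc$ is tame and nonzero, then $Z_{U_J}\ne0$ for some $J\in\Sph$.
\end{nprop}
\begin{proof}
Put
\[
\mathcal{X}=\{x\in\Ch:Z_{U_x^>}\ne0\},\qquad m(x)=\min_{J\notin\Sph}\kappa_J(x).
\]
By (\ref{kappa-pos}), $m$ is positive on $\Ch$.

\emph{Step 1: $\mathcal{X}$ is not empty.} Write $Z=(Z_n)$ in $\Pro(B)$, and choose $n$ such that no transition map into $Z_n$ vanishes. For small regular dominant $x$, the group $U_x^>$ acts trivially on $Z_n$. Such an $x$ lies in $\mathcal{X}$.

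\emph{Step 2: If $x\in\mathcal{X}$, then $Z_{H_{x,y}}\ne0$ for some $y\in X$.} Suppose not, and write $Z=(Z_n)$ in $\Pro(P_x)$. There are finitely many groups $H_{x,y}$, and $\Phi_x(Z)=0$. So for each $n$ there is a single transition map $t:Z_{n'}\to Z_n$ which is killed by $\Phi_x$ and by all the functors of $H_{x,y}$-coinvariants. Since $t$ commutes with $P_x$, it also vanishes on coinvariants for the conjugates of these groups.

Thus $t$ vanishes on $\xi$-coinvariants for every character $\xi$ of $U_x^\ge/U_x^>$, degenerate or not. A smooth representation of a vector group all of whose twisted coinvariants vanish is zero. Applying this to the image of $t$, we find that $t$ vanishes on $U_x^>$-coinvariants. This contradicts $x\in\mathcal{X}$.

\emph{Step 3: $m$ has no maximum on $\mathcal{X}$.} Take $x$ and $y$ as in Step 2. Conjugating by $W_{J(x)}$, we may assume that $\alpha_j(y)\ge0$ for $j\in J(x)$. For small $s>0$, the point $x'=x+sy$ then lies in $\Ch$.

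By \textbf{R1} we may take $s$ so small that $\alpha(x')<1$ for every positive root with $\alpha(x)<1$. Then $U_{x'}^>\subset H_{x,y}$, so $x'\in\mathcal{X}$. By (\ref{kappa-pos}) we have $m(x')>m(x)$.

\emph{Step 4: Conclusion.} Suppose that $m\le1$ on $\mathcal{X}$. Let $m_0$ be a value of $m$ on $\mathcal{X}$, and put $\mathcal{X}_0=\{x\in\mathcal{X}:m(x)\ge m_0\}$. If $x$ is dominant and $m(x)\ge m_0$, the set $\{i:\alpha_i(x)<m_0\}$ is spherical, by the definition of $m$. So by \textbf{R1} the set
\[
\Psi(x)=\{\alpha\in R_+:\alpha(x)\le1\}
\]
takes only finitely many values on $\mathcal{X}_0$.

For $x\in\mathcal{X}_0$, consider the closed polyhedron of dominant $x'$ with $m(x')\ge m_0$ and $\alpha(x')\le1$ for all $\alpha\in\Psi(x)$. It lies in $\mathcal{X}_0$, because $U_{x'}^>\subset U_x^>$ on it. Hence $\mathcal{X}_0$ is a finite union of closed polyhedra. A minimum of finitely many linear functions which is bounded above on a polyhedron attains its maximum there. This contradicts Step 3.

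So there is $x\in\mathcal{X}$ with $m(x)>1$. The set $J=\{i:\alpha_i(x)\le1\}$ is then spherical, and $U_J\subset U_x^>$. Therefore $Z_{U_J}$ surjects onto $Z_{U_x^>}\ne0$.
\end{proof}

\section{The Gluing Theorem}\label{sec-glue}

\subsection{The Complex of a System}

\subsubsection{Construction}
Let $M$ be a system. For $J_0\subset J_1$, the projection $M_{J_1}\to M_{J_0}$ induces a map $\Ind_{J_1}M_{J_1}\to\Ind_{J_0}M_{J_0}$. Put
\[
C^k(M)=\bigoplus_{J_0\subsetneq\dots\subsetneq J_k}\Ind_{J_0}M_{J_0},
\]
where the sum is over chains in $\Sph$. The simplicial differential makes $C^\bullet(M)$ a finite complex; the face which omits $J_0$ uses the map just described. Let $\Gamma(M)\subset C^0(M)$ be the kernel of the first differential. It is a closed subrepresentation. Its elements are the families $(f_J)$ whose values $f_J(g)\in M_J$ are compatible for each $g\in G$.

\subsubsection{Jacquet modules of the complex}\label{acyclic}

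\begin{nprop}
Let $J'\in\Sph$. In $\Pro(P_{J'})$, the complex $C^\bullet(M)_{U_{J'}}$ has cohomology only in degree $0$. The map $(f_J)\mapsto f_{J'}(1)$ identifies this cohomology with $M_{J'}$.
\end{nprop}
\begin{proof}
\emph{Step 1: The Bruhat filtration.} Let $\Fil^n$ be the subcomplex of functions which vanish on $BwP_{J'}$ for all $w$ with $\ell(w)<n$. Then $C^\bullet(M)$ is the limit of the tower $C^\bullet(M)/\Fil^n$. We have
\[
\Fil^n/\Fil^{n+1}=\bigoplus_wC_w^\bullet,
\]
where $w$ runs over the elements of length $n$ which are shortest in $wW_{J'}$.

A chain $J_0\subsetneq\dots\subsetneq J_k$ contributes to $C_w^k$ only if $w$ is shortest in $W_{J_0}wW_{J'}$, that is, if $J_0\cap D(w)=\emptyset$. It then contributes the compactly supported sections of $M_{J_0}$ on $P_{J_0}\backslash P_{J_0}wP_{J'}$. The differential restricts sections and projects their values.

\emph{Step 2: Reduction to constant coefficients.} Filter $(C_w^\bullet)_{U_{J'}}$ by the cardinality of $J_0\cap S(w)$. The associated graded complex is a sum of complexes $C_{w,E}^\bullet$, indexed by $E\subset S(w)$, in which only the chains with $J_0\cap S(w)=E$ appear.

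We have $(M_{J_0})_{U_E}=M_E$ because $M$ is a system. So by \S\ref{geom}, every such chain contributes the same object
\[
N_{w,E}=\Ind_{QU_{J'}}^{P_{J'}}(M_E^w\otimes\chi),
\]
and the face maps between these contributions are the identity. Put
\[
F=D(w)\cup(S(w)\setminus E),\qquad\Sph_E=\{J\in\Sph:J\supset E\},\qquad\Sph_{E,F}=\{J\in\Sph_E:J\cap F\ne\emptyset\}.
\]
The chains which contribute are exactly the chains of $\Sph_E$ that are not contained in $\Sph_{E,F}$. Hence $C^\bullet_{w,E}$ is the relative cochain complex of the pair $(\Sph_E,\Sph_{E,F})$ with coefficients in $N_{w,E}$.

\emph{Step 3: Contractibility.} The poset $\Sph_E$ has a least element, so it is contractible. Suppose that $F\neq\emptyset$. The order-preserving map $J\mapsto E\cup(J\cap F)\subset J$ is a deformation retraction of $\Sph_{E,F}$ onto its subposet of subsets of $E\cup F$. By Lemma \ref{descents} the set $E\cup F$ is spherical, so this subposet has a greatest element. Thus $\Sph_{E,F}$ is contractible and $C^\bullet_{w,E}$ is acyclic.

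The set $F$ is empty only when $w=1$ and $E=J'$. In that case $C^\bullet_{1,J'}$ is the cochain complex of $\Sph_{J'}$ with coefficients in $M_{J'}$. It is the quotient of $C^\bullet(M)_{U_{J'}}$ given by evaluation at $1$. The proposition follows, since limits of towers are exact.
\end{proof}

\subsection{Lifting Vectors}

\subsubsection{Canonical lifts}\label{lift}
Proposition \ref{acyclic} concerns a kernel formed in $\Pc$. The inverse limit of a pro-vector space can be small, so we must also produce actual vectors.

\begin{nlem}
Let $(Z_n)$ be a tower in $\Sm(P_J)$ such that each $(Z_n)_{U_J}$ has finite length. Then for every compact open subgroup $C\subset L_J$, the image of $\varprojlim Z_n$ contains $\varprojlim((Z_n)_{U_J})^C$.
\end{nlem}
\begin{proof}
Choose $x\in\Ch\cap\Lambda^\vee$ with $J(x)=J$. Then $a=x(\varpi)$ is central in $L_J$. The Lie algebra of $U_J$ is topologically generated by the $L_J$-modules $\mathfrak{u}_i$ generated by $\mathfrak{g}_{\alpha_i}$, for $i\notin J$. The element $a$ acts on $\mathfrak{u}_i$ by $\varpi^{\alpha_i(x)}$.

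Choose a $C$-stable $\mathcal{O}$-lattice in each $\mathfrak{u}_i$, and let $U_0$ be the closed subgroup generated by their exponentials. It is normalized by $C$, and $aU_0a^{-1}\subset U_0$. In each algebraic quotient, $U_0$ is compact and $\bigcup_ka^{-k}U_0a^k=U_J$.

Let $e$ be averaging over $U_0$, and let $T=ea$ act on $Z_n^{CU_0}$. The projection
\[
Z_n^{CU_0}\to((Z_n)_{U_J})^C
\]
is onto, and it intertwines $T$ with the invertible operator $a$. The operator $T^k=ea^k$ is averaging over $a^{-k}U_0a^k$ followed by $a^k$. So the kernel of the projection consists of the vectors killed by a power of $T$.

The target is finite-dimensional. Hence the projection has a canonical section, whose image consists of the vectors killed by a polynomial in $T$ with nonzero constant term. These sections commute with the transition maps, and the lemma follows.
\end{proof}

\subsection{Proofs of the Main Statements}

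\subsubsection{Proof of Theorem \ref{thm-glue}}
Let $M$ be a system, and let $Z$ be the kernel of $C^0(M)\to C^1(M)$ in $\Pc$. By Proposition \ref{acyclic} we have $Z_{U_J}=M_J$. In $\Pro(P_J)$ we may represent $Z$ by a tower of subobjects of the smooth quotients of $C^0(M)$. The Jacquet modules of these have finite length, by (\ref{piece}).

Now $\Gamma(M)=\varprojlim Z$ is a subobject of $Z$. So $\Gamma(M)_{U_J}\to M_J$ is a monomorphism. By Lemma \ref{lift} its image contains $M_J^C$ for every $C$, and is therefore dense. We obtain natural isomorphisms
\begin{equation}\label{counit}
\Gamma(M)_{U_J}\xrightarrow{\ \sim\ }M_J,
\end{equation}
induced by evaluation at $1$. Together with Proposition \ref{ind-tame}, this shows that $\Gamma(M)\in\M(G)$.

Conversely, let $V\in\M(G)$ and $M=(V_{U_J})_J$. Frobenius reciprocity gives a morphism $V\to\Gamma(M)$. By (\ref{counit}) it is an isomorphism on all Jacquet modules. Its kernel and cokernel in $\Pc$ are tame and have no nonzero Jacquet modules, so they vanish by Proposition \ref{descent}. Thus $V\cong\Gamma(M)$, and $\Gamma$ is an inverse to the Jacquet functor.

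Closed subrepresentations of $V$ are tame and admissible, and $\Gamma$ takes subsystems to closed subrepresentations. This proves (2). The isomorphism $V\cong\Gamma(M)\subset C^0(M)$ shows that (a) implies (c). Clearly (c) implies (b), and (b) implies (a) by Proposition \ref{ind-tame}. \qed

\subsubsection{Normalized functors}\label{normalized}
Fix $\rho\in\fa^*$ with $\rho(\alpha_i^\vee)=1$ for all $i$. For $\nu\in\fa_J^*$, let $\ab^\nu$ be the positive character of $L_J$ which restricts to $t\mapsto|\nu(t)|$ on the maximal torus. Put
\[
r_JV=V_{U_J}\otimes\ab^{-p_J\rho},\qquad i_JN=\Ind_J(N\otimes\ab^{p_J\rho}).
\]
Let $r^J_{J'}$ and $i^J_{J'}$ be the normalized Jacquet and induction functors of $L_J$. Then $r_{J'}=r^J_{J'}r_J$.

The element $\rho-w^{-1}\rho$ is the sum of the positive roots made negative by $w$. So, exactly as in the reductive case, (\ref{piece}) says that $r_{J'}i_JN$ has a filtration with pieces
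\begin{equation}\label{geom-norm}
i^{J'}_{w^{-1}E}\big((r^J_EN)^w\big),\qquad E=J\cap S(w).
\end{equation}
There is one piece for each $w$ which is shortest in $W_JwW_{J'}$.

\subsubsection{Proof of Corollary \ref{cor-blocks}}
Each $r_JV$ is the product of its Bernstein components, and the functors $r^J_{J'}$ respect inertial classes. Part (1) follows from Theorem \ref{thm-glue}.

For (2), let $\HH_J\subset\HH$ be the affine Hecke algebra of $L_J$. By \S\ref{fin-blocks}, a system in the Iwahori block is a single space $r_\emptyset V$ with compatible actions of all the $\HH_J$, for each of which it is a limit of finite-dimensional modules.

Each defining relation of $\HH$ holds already in some $\HH_J$. Moreover $\HH_J$ is a finite module over $\C[\Lambda^\vee]$. So such a system is the same as a space with a continuous action of $\HH$ which is the limit of a tower of finite-dimensional $\C[\Lambda^\vee]$-modules. Taking continuous duals gives (2).

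For (3), the piece (\ref{geom-norm}) with $N=\sigma$ vanishes unless $J\subset S(w)$. Since $J$ is maximal, Lemma \ref{descents} then forces $D(w)=\emptyset$. So $w=1$ and $J'=J$. The system of $i_J\sigma$ is therefore $\sigma$ at $J$ and zero elsewhere, and it is simple. The same holds for $\Ind_J\sigma$, which differs by a twist of $\sigma$. \qed

\section{The Langlands Classification}\label{sec-class}

\subsection{Exponents}

\subsubsection{Representations with a sign}\label{def-sign}
For an irreducible representation $\sigma$ of $L_J$, define $\re\sigma\in\fa_J^*$ by requiring that $\sigma\otimes\ab^{-\re\sigma}$ have unitary central character. Fix $\eps=\pm$. The \emph{$\eps$-exponents} of $V\in\M(G)$ are the elements $\eps\re\sigma$, where $\sigma$ runs over the irreducible subquotients of all the $r_JV$, counted with multiplicity. We use the same term for representations of $L_J$.

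\begin{de}
We say that $V$ has \emph{sign $\eps$} if there is $\mu\in\Ch^*$ with the following two properties. All $\eps$-exponents $\lambda$ of $V$ satisfy $\lambda\le\mu$. For each $n$, only finitely many of them satisfy $\hgt(\mu-\lambda)\le n$.
\end{de}

An irreducible representation $\tau$ of $L_J$ with $\re\tau=0$ is $\eps$-tempered if and only if all its $\eps$-exponents are $\le0$. For $\eps=-$ this is Casselman's criterion \cite[Prop.~III.2.2]{Wa}. The case $\eps=+$ follows, because Aubert duality transforms exponents by the longest element of $W_J$ \cite[Th\'eor\`eme 1.7]{Au}.

\subsubsection{Standard representations}\label{standard}

\begin{nprop}
Let $(J,\tau,\nu)$ be a Langlands triple, and put $\sigma=\tau\otimes\ab^{\eps\nu}$.
\begin{enumerate}
\item The representation $i_J\sigma$ has sign $\eps$, and all its $\eps$-exponents are $\le\nu$. The part of $r_Ji_J\sigma$ with $\eps$-exponent $\nu$ is $\sigma$.
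\item It has a unique irreducible subrepresentation $V(J,\tau,\nu)$, and this subrepresentation determines the triple.
\end{enumerate}
\end{nprop}
\begin{proof}
An $\eps$-exponent of the piece (\ref{geom-norm}) has the form $\lambda=p_{J'}(w^{-1}\lambda')$, where $\lambda'$ is an $\eps$-exponent of $\sigma$. So $\lambda'=\nu-\sum_{j\in J}c_j\alpha_j$ with $c_j\ge0$. As $w^{-1}\alpha_j>0$ for $j\in J$, we get $\lambda\le p_{J'}(w^{-1}\nu)$. The right side is the average of the elements $uw^{-1}\nu\le\nu$, for $u\in W_{J'}$.

For any dominant $\nu$ we have
\begin{equation}\label{height}
\hgt(\nu-w^{-1}\nu)=\sum_{\beta>0,\ w^{-1}\beta<0}\nu(\beta^\vee).
\end{equation}
In our situation none of these $\ell(w)$ roots lies in $R_J$. With $c=\min_{i\notin J}\nu(\alpha_i^\vee)>0$, we conclude that
\[
\lambda\le\nu\qquad\text{and}\qquad\hgt(\nu-\lambda)\ge c\,\ell(w)/|W_{J'}|.
\]
Each piece has finite length. For $J'=J$ and $w=1$ the piece is $\sigma$. This proves (1).

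Let $V'\subset i_J\sigma$ be a nonzero subrepresentation. By (\ref{frob-eq}), $r_JV'$ maps onto $\sigma$. So $r_JV'$ contains the part of $r_Ji_J\sigma$ with $\eps$-exponent $\nu$. Now intersect the systems of all such $V'$. By \S\ref{envelope} the intersection is a subsystem, and it still contains this part. By Theorem \ref{thm-glue} it corresponds to a nonzero subrepresentation contained in all the others. This is $V=V(J,\tau,\nu)$.

Finally, $\nu$ is the greatest $\eps$-exponent of $V$. It determines $J$, and $\sigma$ is the corresponding part of $r_JV$.
\end{proof}

\subsection{Exhaustion}

\subsubsection{The least dominant majorant}\label{majorant}

\begin{nlem}
Let $\lambda\in\fa_{J'}^*$, and suppose that $\lambda\le\mu$ for some $\mu\in\Ch^*$. Then there is a least dominant element $\lambda^\natural\ge\lambda$. It lies in $\Ch^*$. With $J=J(\lambda^\natural)$, we have $J'\subset J$ and $\lambda^\natural=p_J\lambda$.
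\end{nlem}
\begin{proof}
Consider the set of $c\in\R_{\ge0}^I$ for which $\lambda+\sum c_i\alpha_i$ is dominant. It is closed and nonempty. It is stable under coordinatewise minimum, because $\alpha_i(\alpha_j^\vee)\le0$ for $i\ne j$. So it has a least element $c$, which defines $\lambda^\natural$.

If $c_i>0$ then $\lambda^\natural(\alpha_i^\vee)=0$, since otherwise we could decrease $c_i$. If $j\in J'$ and $c_j=0$, then $\lambda^\natural(\alpha_j^\vee)=\sum_ic_i\alpha_i(\alpha_j^\vee)\le0$, so again it vanishes. Thus $J$ contains both $J'$ and the support of $c$.

If $J$ were not spherical, the inequality $\lambda^\natural\le\mu$ would give
\[
0=\lambda^\natural(\kappa_J^\vee)\ge\mu(\kappa_J^\vee)>0,
\]
which is absurd. So $J$ is spherical, and $\lambda^\natural=p_J\lambda$.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm-class}}
Let $V\in\M(G)$ be irreducible of sign $\eps$. It has an $\eps$-exponent by Proposition \ref{descent}. If $\lambda$ is an $\eps$-exponent of $V$, then so is $\lambda^\natural=p_J\lambda$, because $r_{J'}=r^J_{J'}r_J$. Among the elements $\lambda^\natural$ obtained in this way, choose one, say $\nu$, for which $\hgt(\mu-\nu)$ is least. Put $J=J(\nu)$.

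The part of $r_JV$ with $\eps$-exponent $\nu$ is a nonzero direct factor of finite length. So $r_JV$ has an irreducible quotient $\sigma=\tau\otimes\ab^{\eps\nu}$ with $\re\tau=0$. We claim that $\tau$ is $\eps$-tempered.

Let $\lambda$ be an $\eps$-exponent of $\sigma$. It is also one of $V$, and $p_J\lambda=\nu$. Since $\lambda^\natural$ is dominant and $p_J$ preserves the order,
\[
\lambda^\natural\ge p_J\lambda^\natural\ge p_J\lambda=\nu.
\]
By the choice of $\nu$ we get $\lambda^\natural=\nu$. Hence $\lambda\le\nu$, which proves the claim. By (\ref{frob-eq}), $V$ embeds in $i_J\sigma$, so $V=V(J,\tau,\nu)$. Together with Proposition \ref{standard}, this establishes the bijection.

Now let $V\in\M(G)$ be any irreducible object, and choose $J$ minimal with $r_JV\ne0$. Then $r_JV$ has an irreducible quotient $\sigma$, which is cuspidal, and $V\subset i_J\sigma$. By (\ref{geom-norm}), the $\eps$-exponents of $V$ are of the form $p_{J'}(w^{-1}\eps\re\sigma)$.

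Suppose that $\eps\re\sigma\in X^*$, and let $\mu\in\Ch^*$ be its dominant conjugate. All these exponents are then $\le\mu$. Only finitely many roots have $\mu(\beta^\vee)=0$, so (\ref{height}) shows that $\hgt(\mu-w^{-1}\eps\re\sigma)$ tends to infinity with $\ell(w)$. Hence $V$ has sign $\eps$.

In affine type, let $\mathbf{c}$ be the canonical central coroot. Then $X^*=\{\lambda:\lambda(\mathbf{c})>0\}$ and $\rho(\mathbf{c})=h^\vee$. So $|\omega|=\ab^{k+h^\vee}$ with $k=(\re\sigma)(\mathbf{c})$. If $k\ne0$, then $V$ has the sign of $k$. If $V$ has sign $\eps$, then $\eps k=\mu(\mathbf{c})>0$. This completes the proof. \qed

\section{Langlands Parameters}

\subsection{Parameters for $G$}

\subsubsection{The hyperbolic part}\label{param-def}
The space $\fa^*$ is spanned by the cocharacters of the maximal torus of $G^\vee$. So each $\lambda\in\fa^*$ defines an unramified homomorphism $\ab^\lambda$ from $W_\K$ to this torus.

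By polar decomposition in a reductive Levi subgroup, every parameter for $G$ is conjugate to a product $\phi_0\ab^\lambda$. Here $\phi_0$ is a tempered parameter with values in a Levi subgroup of finite type which centralizes $\lambda$. We call $\ab^\lambda$ the \emph{hyperbolic part}, and say that the parameter has sign $\eps$ if $\eps\lambda\in X^*$. After a further conjugation by $W$, such a parameter has the form
\begin{equation}\label{polar}
\phi=\phi_0\ab^{\eps\nu},\qquad\nu\in\Ch^*,\quad\phi_0\text{ a tempered parameter for }L_{J(\nu)}.
\end{equation}

\subsubsection{Conjugacy and component groups}\label{conj}

\begin{nlem}
Let $\phi$ and $\phi'$ be of the form (\ref{polar}), and put $J=J(\nu)$. If $g\in G^\vee$ conjugates $\phi$ to $\phi'$, then $\nu=\nu'$, and $g$ lies in $L_J^\vee$ and conjugates $\phi_0$ to $\phi_0'$. Moreover $S_\phi$ is the group $S_{\phi_0}$ formed in $L_J^\vee$.
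\end{nlem}
\begin{proof}
Consider the integrable $G^\vee$-module of regular dominant highest weight $x\in\Lambda^\vee$. The image of a Frobenius element under $\phi$ acts on it semisimply. The absolute values of its eigenvalues are the eigenvalues of the hyperbolic part. So $g$ intertwines the two hyperbolic parts on this module.

Comparing extreme eigenvalues gives $\nu(x)=\nu'(x)$ for all such $x$. Hence $\nu=\nu'$, and $g$ preserves the extreme eigenspace. If $g$ lies in the Bruhat cell of $w$, it takes the highest weight vector to a vector with a nonzero component of weight $wx$. So $\nu(wx)=\nu(x)$, which forces $w\in W_J$. Thus $g$ lies in the parabolic subgroup of type $J$.

The same argument with lowest weight modules puts $g$ in the opposite parabolic subgroup. Therefore $g\in L_J^\vee$. It then commutes with $\ab^{\eps\nu}$ and conjugates $\phi_0$ to $\phi_0'$. In particular $Z_{G^\vee}(\phi)=Z_{L_J^\vee}(\phi_0)$.

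Since the $\alpha_i^\vee$ are linearly independent, the map $(\alpha_i^\vee)_{i\notin J}:Z(L_J^\vee)\to(\C^*)^{I\setminus J}$ is surjective on the identity component. Its kernel is $Z(G^\vee)$. Hence $Z(L_J^\vee)=Z(G^\vee)Z(L_J^\vee)^\circ$, and the last assertion follows.
\end{proof}

\subsection{The Correspondence}

\subsubsection{The affine group of $GL_n$}\label{gln}
Let $n\ge2$. Let $\Lambda^\vee$ have basis $e_1,\dots,e_n,\mathbf{c},\mathbf{d}$. Denote the dual basis vectors to $e_i$ and $\mathbf{d}$ by $e_i^*$ and $\delta$. For $0<i<n$ put
\[
\alpha_i=e_i^*-e_{i+1}^*,\qquad\alpha_i^\vee=e_i-e_{i+1},\qquad\alpha_0=\delta+e_n^*-e_1^*,\qquad\alpha_0^\vee=\mathbf{c}+e_n-e_1.
\]
The \emph{affine group of $GL_n$} is the Kac-Moody group of this root datum. The coroot $\mathbf{c}$ is a character of $G^\vee$. We say that a parameter $\phi$ has \emph{non-critical level} if $\mathbf{c}\circ\phi$ is not unitary. This is equivalent to $\phi$ having a sign.

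For $J=I\setminus\{0\}$ we have $L_J\cong GL_n\times\mathbb{G}_m^2$. For $J=I\setminus\{k\}$ with $k>0$, replace $e_i$ by $e_i+\mathbf{c}$ and $e_i^*$ by $e_i^*+\delta$ for $i>k$. This preserves the pairings among these vectors, and gives the same description of $L_J$. So every $L_J$ is a product of general linear groups.

\subsubsection{Proof of Theorem \ref{thm-llc}}
By Lemma \ref{conj}, a conjugacy class of pairs $(\phi,\eta)$ of sign $\eps$ is the same as an element $\nu\in\Ch^*$ together with a class of tempered pairs $(\phi_0,\eta)$ for $L_{J(\nu)}$. Let $\tau$ be the tempered representation which \textbf{LLC} attaches to $(\phi_0,\eta)$ if $\eps=-$, and its Aubert dual if $\eps=+$. By Theorem \ref{thm-class}, the map
\[
(\phi,\eta)\longmapsto V(J(\nu),\tau,\nu)
\]
is a bijection. This proves (1).

Part (2) follows from \S\ref{gln} and the correspondence for general linear groups \cite{HT,He}.

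For (3), Aubert duality preserves blocks, and $V(J,\tau,\nu)$ lies in the Iwahori block of $\M(G)$ exactly when $\tau$ lies in the Iwahori block of $L_J$. So the same bijection needs only the Iwahori case of \textbf{LLC}, which was recalled in \S\ref{fin-llc}. \qed

\end{document}
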